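\documentclass[a4paper]{amsart}
\usepackage{a4wide,amssymb,enumerate}

\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{Setup}{Setup}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Fact}[equation]{Fact}
\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\thesection.\Alph{subsection}}

\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Leb}{Leb}
\newcommand{\on}{\mathord\restriction}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
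\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{Borel Conjecture and dual Borel Conjecture with large continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conjunction of the Borel Conjecture and its dual is consistent with all possible values above $\aleph_1$ of the continuum and of the bounding number. In the Laver model, the dual Borel Conjecture fails.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{History}

A set $X\subseteq 2^\omega$ has \emph{strong measure zero} (smz) if for every sequence $(k_j)_{j\in\omega}$ of natural numbers there are $t_j\in 2^{k_j}$ such that each element of $X$ extends some $t_j$. By a theorem of Galvin, Mycielski and Solovay, this happens iff $X+M\ne 2^\omega$ for all meager $M$. Dually, $X$ is \emph{strongly meager} (sm) if $X+Z\neq 2^\omega$ for all null $Z$. The Borel Conjecture (BC) says that there is no uncountable smz set, and the dual Borel Conjecture (dBC) says that there is no uncountable sm set.

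Both statements fail under CH. Laver~\cite{La} found a model of BC, and Carlson~\cite{Ca} a model of dBC. Goldstern, Kellner, Shelah and Wohofsky~\cite{GKSW} found a model of BC+dBC. In their model, $\fc=\aleph_2$.

Taken separately, each conjecture allows a larger continuum. For dBC one adds many Cohen reals. For BC, Judah, Shelah and Woodin~\cite{JSW} add many random reals to the Laver model, which leaves $\fb=\fd=\aleph_2$. To our knowledge, no model of BC+dBC with $\fc>\aleph_2$ was known, nor even a model of BC with $\fb>\aleph_2$.

\subsection*{The problem}

The usual ways of enlarging the continuum do not work for BC+dBC:
\begin{itemize}
\item If $\operatorname{cov}(\mathcal M)>\aleph_1$, all sets of size $\aleph_1$ are smz. This excludes long finite support iterations.
\item If $\operatorname{cov}(\mathcal N)>\aleph_1$, all sets of size $\aleph_1$ are sm. This excludes the method of~\cite{JSW}.
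\item BC implies $\fb>\aleph_1$ (Rothberger~\cite{Ro}). This excludes $\omega^\omega$-bounding products over a model of CH.
\item Countable support iterations stop at $\aleph_2$. So does the construction in~\cite{GKSW}, whose intermediate models satisfy CH.
\end{itemize}
This is a case of the general problem of making the continuum large while avoiding Cohen reals; see \cite[Problem~2.13]{Sh}. We prove:

\begin{ThmA}
Assume CH. Let $\lambda\ge\aleph_2$ be regular and let $\kappa=\kappa^{\aleph_0}\ge\lambda$. Then some cofinality preserving forcing extension satisfies
\[
\mathrm{BC}\ +\ \mathrm{dBC}\ +\ \fb=\fd=\lambda\ +\ \fc=\kappa .
\]
\end{ThmA}

The range of values for $\fb$ and $\fc$ cannot be enlarged: ZFC proves that $\fb$ is regular and that $\fb\le\fc=\fc^{\aleph_0}$, and BC implies $\fb\ge\aleph_2$. For example, we can have $\fb=\fc=\aleph_3$, or $\fc=\aleph_{\omega_1}$. We leave open whether BC+dBC is consistent with $\fb<\fd$.

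As in~\cite{GKSW}, a $\sigma$-closed preparation is followed by a ccc forcing. However, our ccc forcing is not built as an iteration. It consists of the open sets of topologies defined from a single idempotent ultrafilter. This ultrafilter is constructed one coordinate at a time. At each coordinate we obtain an idempotent from a forcing of size at most $\aleph_1$, however many coordinates came before. That is why the preparation can be a product and has the $\aleph_2$-cc.

In~\cite{GKSW} it is asked whether the Laver model already satisfies dBC, and whether one Laver real makes all old uncountable sets non-sm. The first question goes back to Judah and Shelah~\cite{JS}, and is listed as open, also for the Miller model, in~\cite{Ci}. Bartoszy\'nski and Shelah~\cite{BS1} showed that sm sets in the Laver model have size at most $\aleph_1$. This bound is attained:

\begin{ThmB}
There are uncountable sm sets in the Laver, Mathias and Miller models. Consistently, an uncountable ground model set is sm after adding one Laver real.
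\end{ThmB}

\subsection*{Prerequisites}

Apart from basic forcing theory, Theorem~A needs only the Ellis--Numakura lemma: a nonempty compact Hausdorff semigroup in which all maps $q\mapsto q+r$ are continuous has an idempotent (see~\cite{HS}). Theorem~B needs a guessing principle from~\cite{MHD,BD}, which we quote as Fact~\ref{fact:diamond}.

Several other ideas are adapted from earlier work, although we prove everything we use about them.
\begin{itemize}
\item The way a fast generic sequence destroys smz is Laver's; our version is closest to the ultralaver argument in~\cite{GKSW}.
\item The null sets witnessing dBC descend from~\cite{Ca}, \cite{BS2} and the Janus forcing of~\cite{GKSW}. Random linear maps replace the finite combinatorial lemma used there.
\item The sets $A^*$ in Lemma~\ref{lem:idem} come from the Galvin--Glazer proof of Hindman's theorem. Topologies defined by idempotents are also classical. For both, see~\cite{HS}.
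\item The ``points'' of Section~\ref{sec:points} are modelled on the generic coherent Suslin tree. Their role is similar to that of the supports in the pseudo-products of~\cite{FSS} and the guided products of~\cite{KS}.
\end{itemize}

\subsection*{Notation and some basic facts}

We regard $2^k$, $2^\omega$ and $K=\prod_{n\in\omega}2^n$ as vector spaces over the field with two elements. In a forcing notion, smaller means stronger.

In the definition of smz we can require that each element of $X$ extends \emph{infinitely many} $t_j$: split $\omega$ into infinitely many infinite sets and apply the definition to each.

Let $\bC$ be the forcing that adds a function from $\omega_1$ to $\omega_1$ by countable initial segments. It adds a generic filter for each $\sigma$-closed forcing of size at most $\aleph_1$. (Read the generic function as a list of conditions, and keep those which are below all conditions kept earlier.)

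\subsection*{Annotated contents}
\begin{description}
\item[Section~\ref{sec:uf}] Two operations on ultrafilters: passing to an idempotent, and adding a coordinate.
\item[Section~\ref{sec:con}] The preparation, the idempotent $e$ and the ccc forcing $\bP$. The values of $\fb$, $\fd$ and $\fc$.
\item[Section~\ref{sec:proof}] An uncountable set in the extension is neither smz nor sm. This completes Theorem~A.
\item[Section~\ref{sec:laver}] The proof of Theorem~B, which can be read independently.
\end{description}

\section{Idempotent ultrafilters}\label{sec:uf}

Until the end of Section~\ref{sec:proof} we assume CH, fix $\kappa$ and $\lambda$ as in Theorem~A, and let $\theta$ be the ordinal sum $\kappa+\lambda$. So $|\theta|=\kappa$ and $\cf(\theta)=\lambda$. We also fix a nonprincipal ultrafilter $D$ on $\omega$.

This section provides the two steps of our recursion:
\begin{enumerate}
\item From an ultrafilter $p$ we pass to an idempotent which is well approximated by countable combinations of $p$ (Lemma~\ref{lem:idem}).
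\item We add a new coordinate, carrying linear maps with a prescribed limit (Lemma~\ref{lem:row}).
\end{enumerate}

\subsection{Letters, rows and tame ultrafilters}

\begin{Def}
\begin{itemize}
\item A \emph{letter} of \emph{height} $k$ is a sequence $a=(a^n)_{n<k}$ of linear maps $a^n:2^k\to 2^n$. We write $\hgt(a)=k$, and $a^n(z)=a^n(z\on k)$ for $z\in2^\omega$.
\item $L_k$ is the finite set of letters of height $k$, and $L=\bigcup_k L_k$. We order $L$ in type $\omega$ so that heights do not decrease.
\item For $x\subseteq\theta\times L$, the $\alpha$-th \emph{row} is $x_\alpha=\{a:(\alpha,a)\in x\}$, and $x\on u=x\cap(u\times L)$. If $x_0$ is finite, $\hgt(x)$ is the largest height of a letter in $x_0$ (or $0$, if $x_0$ is empty).
\item $G$ is the group of finite subsets of $\theta\times L$, with symmetric difference as addition.
\item A \emph{support} is a countable set $u\subseteq\theta$ with $0\in u$. A function on $G$ \emph{has support} $u$ if its value at $x$ depends only on $x\on u$. Likewise for subsets of $G$.
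\item $\cB$ is the algebra of subsets of $G$ that have a support.
\end{itemize}
\end{Def}

If $A$ has support $u$, then $A+x$ depends only on $x\on u$. In particular, $A$ has only countably many translates.

{}From now on, ultrafilters other than $D$ are ultrafilters on $\cB$. They carry the compact Stone topology. We write $\forall^q x$ for ``for $q$-almost all $x$''. If $F$ has a support and takes values in a compact metrizable space, such as $[0,\infty]$, then $\lim_{x\to q}F(x)$ exists and depends continuously on $q$.

\begin{Def}
For ultrafilters $q$ and $\bar r=(r_k)_{k\in\omega}$, define ultrafilters $\lim_D\bar r$ and $q\oplus\bar r$ by
\begin{align*}
A\in\textstyle\lim_D\bar r&\iff\{k:A\in r_k\}\in D,\\
A\in q\oplus\bar r&\iff(\forall^qx)\,(\forall^{r_{\hgt(x)}}y)\ x+y\in A.
\end{align*}
If all $r_k$ equal $r$, we write $q+r$ for $q\oplus\bar r$. An \emph{idempotent} is an ultrafilter $q$ with $q+q=q$.

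Let $\gen q$ be the least set containing $q$ and closed under $\lim_D$ and $\oplus$, and let $S(q)$ be its topological closure. A set of ultrafilters is \emph{stable} if it is topologically closed and closed under $\oplus$.
\end{Def}

The operation $+$ is associative, and $q\mapsto q+r$ is continuous. Our two operations have countable arity, so $|\gen q|\le\fc=\aleph_1$. We will often use the following principle:
\begin{equation}\label{eq:stable}
\text{A stable set containing $q$ includes $S(q)$.}
\end{equation}
A $\sigma$-closed forcing changes neither $\cB$ nor $\gen q$. Hence old ultrafilters remain ultrafilters, and ``$r\in S(q)$'' is absolute.

\begin{Def}
An ultrafilter $q$ is \emph{tame} if for each support $u$ and each $h:u\to\omega$ it contains
\[
T(u,h)=\{x:\ x_0\ne\emptyset,\text{ and }h(\alpha)\le\hgt(a)\le\hgt(x)\text{ for all }\alpha\in u,\ a\in x_\alpha\}.
\]
It \emph{lives below} $\beta$ if $(\forall^qx)\ x\on(u\setminus\beta)=\emptyset$ for each support $u$. Two ultrafilters \emph{agree below} $\beta$ if they contain the same sets with a support $u\subseteq\beta$.
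\end{Def}

\begin{Fact}\label{fact:tame}
\begin{enumerate}
\item Let $q$ be tame, and let $\sigma\subseteq u\times L$ have finite rows, where $u$ is a support. Then for $q$-almost all $x$ and all $\alpha\in u$, the letters of $x_\alpha$ are higher than those of $\sigma_\alpha$, and $\hgt(\sigma+x)=\hgt(x)$. Also, $\hgt(x)$ tends to infinity along $q$.
\item The following sets are stable: the tame ultrafilters; the ultrafilters living below $\beta$; the ultrafilters agreeing below $\beta$ with a given idempotent.
\end{enumerate}
\end{Fact}

\subsection{Adding an idempotent}

\begin{Lem}\label{lem:closure}
Let $q$ be tame.
\begin{enumerate}
\item If $r\in S(q)$ and $\cA\subseteq r$ is countable, then some member of $\gen q$ includes $\cA$.
\item $S(q)$ is stable. In particular, it contains an idempotent.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Choose $r_k\in\gen q$ containing the first $k$ sets of $\cA$, and take $\lim_D\bar r$.

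(2) Let $r,s_k\in S(q)$, and let $A\in r\oplus\bar s$ have support $u$. We must find a member of $\gen q$ containing $A$. Fix an injection $h:u\to\omega$. As $r$ is tame,
\[
A'=\{x\in T(u,h):A+x\in s_{\hgt(x)}\}\in r .
\]
Choose $r'\in\gen q$ containing $A'$. The elements $x\in A'$ of height $k$ have only finitely many restrictions $x\on u$, so they give only finitely many sets $A+x$. These all lie in $s_k$, hence also in some $s'_k\in\gen q$. Now $A\in r'\oplus\bar s'\in\gen q$. The idempotent is given by the Ellis--Numakura lemma.
\end{proof}

\begin{Def}
An idempotent $r$ is a \emph{$p$-idempotent} if for every countable $\cA\subseteq r$ there is a $q\in\gen p$ such that $\cA\subseteq q$ and $r\in S(q)$.
\end{Def}

This implies $r\in S(p)$, and it remains true in $\sigma$-closed extensions.

\begin{Lem}\label{lem:idem}
If $p$ is tame, then $\bC$ adds a $p$-idempotent.
\end{Lem}

\begin{proof}
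Order $\gen p$ by letting $q'\le q$ iff $q'\in\gen q$. The $D$-limit of a decreasing sequence is a lower bound, since it is also the $D$-limit of any finite modification of that sequence. So this quasiorder is $\sigma$-closed and of size at most $\aleph_1$, and $\bC$ adds a generic filter $H$ for it.

Say that $q$ \emph{settles} $A\in\cB$ if $A$ lies in all members of $S(q)$ or in none. We claim that such $q$ are dense. Given $q_0$, take an idempotent $r\in S(q_0)$. Replacing $A$ by its complement if necessary, assume $A\in r$. Put $A^*=\{x\in A:A+x\in r\}$. Since $r+r=r$, the countable family
\[
\cA=\{A^*\}\cup\{A^*+x:x\in A^*\}
\]
is included in $r$. By Lemma~\ref{lem:closure}(1) it is included in some $q\le q_0$. The ultrafilters including $\cA$ form a stable set, so $q$ settles $A$.

Now work in the extension. The sets $S(q)$ for $q\in H$ form a downward directed family of compact semigroups. By the claim, their intersection is a singleton $\{r\}$, and so $r$ is idempotent. Let $\cA\subseteq r$ be countable. By $\sigma$-closure and genericity, one $q\in H$ settles all members of $\cA$. Since $r\in S(q)$, we have $\cA\subseteq q$.
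\end{proof}

\subsection{Adding a row}

Let $0<\beta<\theta$, and let $d$ be a tame ultrafilter living below $\beta$. Putting a random letter into row $\beta$ gives a finitely additive probability measure on $\cB$:
\[
\mu(A)=\lim_{x\to d}\frac{|\{a\in L_{\hgt(x)}:x+\{(\beta,a)\}\in A\}|}{|L_{\hgt(x)}|}.
\]
Consider the functions $f$ on $G$ which have a support contained in $\beta$ and satisfy $f(x)\in2^{\hgt(x)}$. Their classes $[f]$ modulo $d$ form a vector space $\cV(d)$ of size at most $\kappa^{\aleph_0}=\kappa$.

\begin{Lem}\label{lem:row}
For every linear map $\Pi:\cV(d)\to K$ there is an ultrafilter $p$ such that:
\begin{enumerate}
\item $p$ contains all sets of $\mu$-measure $1$.
\item $p$ is tame, lives below $\beta+1$, and agrees with $d$ below $\beta$.
\item For each $f$ as above and each $n$, the following holds for $p$-almost all $x$: the row $x_\beta$ consists of one letter $a$, we have $\hgt(a)=\hgt(x)>n$, the map $a^n$ is onto, and $a^n(f(x))=\Pi[f](n)$.
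\end{enumerate}
\end{Lem}

\begin{proof}
Item (1) implies (2). It also implies all of (3) except the last equation, since the proportion of surjections among the linear maps $2^k\to2^n$ tends to $1$ as $k\to\infty$.

By linearity, it is enough to arrange the last equation for representatives of a basis. Take finitely many of them, $f_1,\dots,f_m$, and let $N\in\omega$. For $d$-almost all $x$, the vectors $f_1(x),\dots,f_m(x)$ are linearly independent. So the set on which the equation holds for all these $f_j$ and all $n<N$ has $\mu$-measure $\prod_{n<N}2^{-mn}>0$. Thus these sets, together with the sets of measure $1$, have the finite intersection property.
\end{proof}

\section{The forcing construction}\label{sec:con}

Our forcing has the form $(\bA\times\bS)*\bP$. The factor $\bA$ adds an idempotent $e$, the factor $\bS$ adds a family of countable sets $\Sigma_u$, and $\bP$ consists of the open sets of the topologies that $e$ defines on these sets.

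\subsection{The preparatory forcing}

Let $\bA$ be the countable support product of $\theta$ copies of
\[
\{\text{countable partial functions from $\kappa$ to $K$}\}\times\bC .
\]
For $\beta\le\theta$, let $V_\beta$ be the extension of $V$ by the first $\beta$ copies. We define ultrafilters $d_\beta\in V_\beta$ (for $0<\beta\le\theta$) and $p_\beta,e_\beta\in V_{\beta+1}$ (for $\beta<\theta$). Formally, the recursion chooses names in $V$, so that its first $\beta$ stages lie in $V_\beta$. We maintain:
\begin{equation}\label{eq:coh}
\parbox{0.8\textwidth}{$d_\beta$ lives below $\beta$, and $p_\beta$ and $e_\beta$ live below $\beta+1$. All three are tame, and they agree with $e_\gamma$ below $\gamma+1$ for each $\gamma<\beta$.}
\end{equation}
\begin{itemize}
\item If $\beta=\gamma+1$, let $d_\beta=e_\gamma$.
\item If $\cf(\beta)=\omega$, let $d_\beta=\lim_D(e_{\beta_k})_{k\in\omega}$ for an increasing cofinal sequence $(\beta_k)_{k\in\omega}$.
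\item Let $\cf(\beta)>\omega$. Given $A$ with support $u$, choose $\delta<\beta$ with $u\cap\beta\subseteq\delta+1$, and put $A\in d_\beta$ iff $A\in e_\delta$. By~\eqref{eq:coh}, the choice of $\delta$ does not matter.
\item Choose $a_k\in L_k$, and let $p_0$ be the image of $D$ under $k\mapsto\{(0,a_k)\}$.
\item For $0<\beta<\theta$, choose in $V_\beta$ a basis of $\cV(d_\beta)$, indexed by a subset of $\kappa$. The $\beta$-th generic function from $\kappa$ to $K$ assigns values to this basis, and so defines a linear map $\Pi_\beta$. Let $p_\beta$ be given by Lemma~\ref{lem:row} for $d_\beta$ and $\Pi_\beta$.
\item Use the $\beta$-th copy of $\bC$ to get a $p_\beta$-idempotent $e_\beta$.
\end{itemize}
Property~\eqref{eq:coh} follows inductively from Lemma~\ref{lem:row}(2), Fact~\ref{fact:tame}(2) and~\eqref{eq:stable}.

Let $e=d_\theta$. It agrees with each $e_\gamma$ below $\gamma+1$. Since all supports are bounded in $\theta$, it is a tame idempotent. Moreover,
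\begin{equation}\label{eq:nonempty}
(\forall^ex)\ x_\alpha\neq\emptyset\qquad\text{for each }\alpha<\theta,
\end{equation}
because the tame ultrafilters with this property form a stable set containing $p_\alpha$, and hence $e_\alpha$.

\subsection{Points}\label{sec:points}

An \emph{array} $\sigma$ is a subset of $u\times L$ with finite rows, together with the support $u=\dom(\sigma)$. For $x\in G$, we write $\sigma+x$ for the array $\sigma+(x\on u)$ with the same domain. An array $\tau$ \emph{extends} $\sigma$ if $\dom(\tau)\supseteq u$ and $\tau\on u=\sigma$.

Let $\bS$ be the set of arrays, where $\tau\le\sigma$ iff $\tau$ extends $\sigma+x$ for some $x\in G$. Finite changes turn a decreasing $\omega$-sequence into a chain of extensions, so $\bS$ is $\sigma$-closed. By CH and the $\Delta$-system lemma, the $\sigma$-closed forcing $\bA\times\bS$ is $\aleph_2$-cc. So it preserves cofinalities, CH and $\kappa^{\aleph_0}=\kappa$.

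Let $\Sigma$ be $\bS$-generic over $V_\theta$. Unless stated otherwise, we now work in $W=V_\theta[\Sigma]$. Members of $\Sigma$ are called \emph{points}. The set $\Sigma_u$ of points with domain $u$ has the form $\{\sigma+x:x\in G\}$, so it is countable. For $u\subseteq v$, restriction maps $\Sigma_v$ onto $\Sigma_u$. Using this map, we apply functions on $\Sigma_u$ to points with larger domains as well.

\begin{Lem}\label{lem:suslin}
Let $(\sigma_i)_{i<\omega_1}$ be points and let $n\in\omega$. Then there is a point which extends $\sigma_i$ for at least $n$ indices $i$.
\end{Lem}

\begin{proof}
Work in $V_\theta$, and suppose that $\tau_0$ forces $(\dot\sigma_i)_{i<\omega_1}$ to be a counterexample. For $\tau\le\tau_0$ let
\[
I(\tau)=\{i:\tau\Vdash\text{``$\check\tau$ extends $\dot\sigma_i$''}\}.
\]
This set has fewer than $n$ elements, and it can only grow when $\tau$ is extended. Call $\tau$ \emph{full} if $I(\rho)=I(\tau)$ for all $\rho$ extending $\tau$. Every $\tau\le\tau_0$ has a full extension, and extensions of full arrays are full.

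Build a chain of extensions $\tau_0,\tau_1,\dots$ as follows. At step $m$, bookkeeping provides a finite $x\subseteq\dom(\tau_m)\times L$. Take a full extension $\rho$ of $\tau_m+x$, and let $\tau_{m+1}=\rho+x$. In this way we get a union $\tau$ such that all arrays $\tau+x$ are full.

Choose $i$ outside the countable set $\bigcup_xI(\tau+x)$. Let $\rho\le\tau$ decide $\dot\sigma_i$ to be $\sigma$. We may assume $\rho\le\sigma$, and after a finite change that $\rho$ extends $\sigma$. Then $i\in I(\rho)$. But $\rho$ extends some $\tau+x$, which is full, a contradiction.
\end{proof}

\subsection{The ccc forcing $\bP$}

\begin{Def}
A set $B\subseteq\Sigma_u$ is \emph{$q$-open} if $(\forall^qx)\ \sigma+x\in B$ for all $\sigma\in B$. We give $\Sigma_u$ the topology of $e$-open sets. Let $\bP_u$ consist of the nonempty open subsets of $\Sigma_u$, and let $\bP=\bigcup_u\bP_u$. For $B\in\bP_u$ and $C\in\bP_v$, put $C\le B$ iff $v\supseteq u$ and $\tau\on u\in B$ for all $\tau\in C$.
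\end{Def}

The restriction maps $\Sigma_v\to\Sigma_u$ are continuous and open, so $\bP_u$ is a complete subforcing of $\bP$. A condition is equivalent to its preimage in any larger $\Sigma_v$. Two conditions containing points with a common extension are compatible. So $\bP$ is ccc, by Lemma~\ref{lem:suslin}. It has size $\kappa$, and each name for a real is equivalent to a $\bP_u$-name for some $u$.

A function $f$ from $\Sigma_u$ to a compact metrizable space is continuous iff $f(\sigma)=\lim_{x\to e}f(\sigma+x)$ for all $\sigma$.

\begin{Lem}\label{lem:onestep}
Let $B_0\subseteq B_1\subseteq\cdots$ be open subsets of $\Sigma_u$ with dense union. Then each $\sigma\in\Sigma_u$ satisfies $(\forall^ex)\ \sigma+x\in B_{\hgt(x)}$.
\end{Lem}

\begin{proof}
Let $N$ be the complement of the union, and suppose that $(\forall^ex)\ \sigma+x\in N$. As $e+e=e$, the set $\{\tau\in N:(\forall^ey)\ \tau+y\in N\}$ is then nonempty and open, contradicting density. So for almost all $x$, the point $\sigma+x$ lies in some $B_k$. For such $x$ and almost all $y$, we have $\sigma+x+y\in B_k$ and $\hgt(x+y)\ge k$. Now use $e+e=e$ again.
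\end{proof}

\begin{Lem}[Pure decision]\label{lem:read}
Let $\dot f$ be a $\bP_u$-name for an element of a compact zero-dimensional metrizable space $Y$. Then there is a continuous $f:\Sigma_u\to Y$ such that for all $B\in\bP_u$ and all clopen $O\subseteq Y$,
\[
B\Vdash\dot f\in O\iff f[B]\subseteq O .
\]
\end{Lem}

We say that $f$ \emph{reads} $\dot f$. The equivalence then holds for conditions with larger supports too.

\begin{proof}
Embedding $Y$ into $2^\omega$, we see that it suffices to treat a name for a single bit. For $l\in2$, let $C_l$ be the union of all conditions in $\bP_u$ forcing the value $l$. These two open sets are disjoint and their union is dense. Let $\sigma\in\Sigma_u$. By Lemma~\ref{lem:onestep}, there is an $l$ with $(\forall^ex)\ \sigma+x\in C_l$. Then $C_l\cup\{\sigma\}$ is open and has $C_l$ as a dense subset, so it forces the value $l$. Hence $\sigma\in C_l$. Thus $C_0$ and $C_1$ partition $\Sigma_u$.
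\end{proof}

\subsection{The generic rows}

By tameness, the map $\sigma\mapsto\sigma_\alpha\in 2^L$ is continuous. It reads a $\bP_{\{0,\alpha\}}$-name $\dot g_\alpha$ for a subset of $L$. Each point $\sigma$ with $\alpha\in\dom(\sigma)$ has a neighborhood forcing that $\sigma_\alpha$ is an initial segment of $\dot g_\alpha$. By~\eqref{eq:nonempty} and tameness, every neighborhood of $\sigma$ contains points with arbitrarily long $\alpha$-th row. So $\dot g_\alpha$ is forced to be infinite. Let $(\dot a_{\alpha,j})_{j\in\omega}$ be its increasing enumeration. (We count the letters of a row starting from $0$.)

\begin{Lem}\label{lem:dom}
Let $\alpha<\theta$ be a successor ordinal, let $u\subseteq\alpha$, and let $\dot f$ be a $\bP_u$-name for an element of $\omega^\omega$. Then $\bP$ forces that $\dot f(j)<\hgt(\dot a_{\alpha,j})$ for all but finitely many $j$.
\end{Lem}

\begin{proof}
Let $f:\Sigma_u\to(\omega+1)^\omega$ read $\dot f$. Let $C_m$ be the set of $\sigma\in\Sigma_{u\cup\{\alpha\}}$ such that, whenever $m\le j<|\sigma_\alpha|$, the $j$-th letter of $\sigma_\alpha$ has height greater than $f(\sigma)(j)$. These sets cover $\Sigma_{u\cup\{\alpha\}}$.

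We check that $C_m$ is $p_\alpha$-open. Let $\sigma\in C_m$, and recall that $p_\alpha$ agrees with $e$ below $\alpha$. For $p_\alpha$-almost all $x$, adding $x$ appends one letter of height $\hgt(x)$ to $\sigma_\alpha$. By continuity, it does not change the finite values $f(\sigma)(j)$ for $m\le j<|\sigma_\alpha|$. For $j=|\sigma_\alpha|$, Lemma~\ref{lem:onestep} applied to $B_k=\{\tau:f(\tau)(j)<k\}$ gives $f(\sigma+x)(j)<\hgt(x)$. So $\sigma+x\in C_m$.

The ultrafilters $q$ for which $C_m$ is $q$-open form a stable set. So $C_m$ is $e_\alpha$-open, and therefore open. Let $j\ge m$. Every condition below $C_m$ contains a point $\tau$ with $|\tau_\alpha|>j$, and a neighborhood of $\tau$ forces $\dot f(j)<\hgt(\dot a_{\alpha,j})$. So $C_m$ forces this inequality.
\end{proof}

\begin{Cor}\label{cor:card}
$\bP$ forces $\fb=\fd=\lambda$ and $\fc=\kappa$.
\end{Cor}

\begin{proof}
By Lemma~\ref{lem:dom}, the functions $j\mapsto\hgt(\dot a_{\alpha,j})$, for successor $\alpha<\theta$, form a dominating family which is strictly increasing modulo finite. So $\fb=\fd=\cf(\theta)$ and $\fc\ge|\theta|$. Counting names gives $\fc\le\kappa$.
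\end{proof}

\section{The proof of \textup{BC+dBC}}\label{sec:proof}

Subsets of smz sets are smz, and likewise for sm. So it suffices to consider sets of size $\aleph_1$.

\begin{Setup}
Let $(\dot z_i)_{i<\omega_1}$ be $\bP$-names which are forced to be pairwise distinct reals, and let $\dot X=\{\dot z_i:i<\omega_1\}$. Let $z_i:\Sigma_{u_i}\to2^\omega$ read $\dot z_i$. Fix a successor ordinal $\alpha<\theta$ such that $u_i\subseteq\alpha$ for all $i$, and such that $(u_i,z_i)_{i<\omega_1}\in V_\alpha[\Sigma]$.
\end{Setup}

Such an $\alpha$ exists, because each pair $(u_i,z_i)$ lies in $V$, the preparation is $\aleph_2$-cc, and $\cf(\theta)\ge\aleph_2$. We will show that row $\alpha$ witnesses both that $\dot X$ is not smz and that it is not sm.

For a point $\sigma$ whose domain includes $u_i$, put
\[
f_{i,\sigma}(x)=z_i(\sigma+x)\on\hgt(x).
\]
This function depends only on $\sigma\on u_i$, and it represents an element of $\cV(d_\alpha)$. For $i\ne i'$, the open sets $B_k=\{\tau:z_i(\tau)\on k\ne z_{i'}(\tau)\on k\}$ have dense union. Since $d_\alpha$ agrees with $e$ below $\alpha$, Lemma~\ref{lem:onestep} gives
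\begin{equation}\label{eq:sep}
[f_{i,\sigma}]\ne[f_{i',\sigma}]\qquad\text{whenever }i\neq i'\text{ and }\dom(\sigma)\supseteq u_i\cup u_{i'} .
\end{equation}

Let $\cT$ be the stable set of tame ultrafilters that agree with $e$ below $\alpha$. It contains $d_\beta$, $p_\beta$ and $e_\beta$ for $\beta\ge\alpha$. By continuity,
\begin{equation}\label{eq:cont}
\lim_{y\to r}z_i(\sigma+y)=z_i(\sigma)\qquad\text{for all }r\in\cT .
\end{equation}

\subsection{The Borel Conjecture}

A cover of $\dot X$ guesses one element of $2^{\hgt(a)}$ for each letter $a$ in row $\alpha$. We will have to average such guesses over the letters in later rows, so we allow fractional guesses.

\begin{Def}
Let $u$ be a support containing $\alpha$. A \emph{weight} on $u$ assigns a number $w(\sigma,a,s)\ge0$ to all $\sigma\in\Sigma_u$, $a\in L$ and $s\in2^{\hgt(a)}$, in such a way that $\sum_sw(\sigma,a,s)\le1$. No continuity is required. For $\sigma\in\Sigma_{u\cup u_i}$ and $x\in G$, put
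\[
w_i(\sigma,a)=w\bigl(\sigma,a,z_i(\sigma)\on\hgt(a)\bigr),\qquad
\Delta^w_i(\sigma,x)=\sum_{a\in x_\alpha}w_i(\sigma+x,a).
\]
We say that $i$ \emph{escapes $w$ along $q$} if $\lim_{x\to q}\Delta_i^w(\sigma,x)=0$ for all $\sigma\in\Sigma_{u\cup u_i}$. An ultrafilter $q\in\cT$ is \emph{good} if for each weight $w$, all but countably many $i$ escape $w$ along $q$.
\end{Def}

Regarding $w$ as a weight on a larger support does not change which $i$ escape. For $r\in\cT$, define the weight $w^r$ by $w^r(\sigma,a,s)=\lim_{y\to r}w(\sigma+y,a,s)$. By~\eqref{eq:cont},
\begin{equation}\label{eq:wr}
\lim_{y\to r}w_i(\sigma+y,a)=(w^r)_i(\sigma,a).
\end{equation}

\begin{Lem}\label{lem:good}
\begin{enumerate}
\item $p_\alpha$ is good.
\item If $p$ is good, then so is every member of $\gen p$.
\item If $p$ is good, then so is every $p$-idempotent.
\item If $\alpha<\beta<\theta$ and $d_\beta$ is good, then so is $p_\beta$.
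\item $e$ is good.
\end{enumerate}
\end{Lem}

\begin{proof}
All these ultrafilters lie in $\cT$. Fix a weight $w$ on $u$.

(1) Suppose that uncountably many $i$ do not escape. Then there are an $n\ge1$ and uncountably many $i$ with points $\sigma_i\in\Sigma_{u\cup u_i}$ such that $\lim_{x\to p_\alpha}\Delta_i^w(\sigma_i,x)>1/n$. By Lemma~\ref{lem:suslin}, some point $\sigma$ extends $\sigma_i$ for all $i$ in an $n$-element set $I$. For $p_\alpha$-almost all $x$, the row $x_\alpha$ consists of one letter $a$ of height $\hgt(x)$, and
\[
w(\sigma+x,a,f_{i,\sigma}(x))>1/n\qquad\text{for all }i\in I .
\]
By~\eqref{eq:sep}, the $n$ sequences $f_{i,\sigma}(x)$ are distinct for almost all $x$. This contradicts $\sum_sw(\sigma+x,a,s)\le1$.

(2) An index that escapes $w$ along each $r_k$ also escapes it along $\lim_D\bar r$. So it remains to consider $q\oplus\bar r$, where $q$ and all $r_k$ are good. Define a weight by
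\[
w'(\tau,a,s)=w^{r_{\hgt(\tau)}}(\tau,a,s).
\]
All but countably many $i$ escape $w'$ along $q$ and escape $w$ along every $r_k$. Fix such an $i$ and a point $\sigma$. For each $x$, and for almost all $y$ with respect to any tame ultrafilter, the rows $x_\alpha$ and $y_\alpha$ are disjoint, and so
\[
\Delta_i^w(\sigma,x+y)=\sum_{a\in x_\alpha}w_i(\sigma+x+y,a)+\Delta_i^w(\sigma+x,y).
\]
For $q$-almost all $x$ we have $\hgt(\sigma+x)=\hgt(x)$. For these $x$, by~\eqref{eq:wr}, the right side tends to $\Delta_i^{w'}(\sigma,x)$ as $y\to r_{\hgt(x)}$. This in turn tends to $0$ as $x\to q$. So $i$ escapes $w$ along $q\oplus\bar r$.

(3) Let $r$ be a $p$-idempotent and put $\bar w=w^r$. Since $r+r=r$, also $\bar w^r=\bar w$. As $\Sigma_u$ is countable, these two equations are witnessed by countably many sets in $r$. So there is a $q\in\gen p$ with
\[
w^q=\bar w^q=\bar w\qquad\text{and}\qquad r\in S(q).
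\]
By (2), all but countably many $i$ escape both $w$ and $\bar w$ along $q$. Fix such an $i$, and define on $\Sigma_{u\cup u_i}$
\[
F(\sigma)=\sum_{a\in\sigma_\alpha}w_i(\sigma,a),\qquad
\bar F(\sigma)=\sum_{a\in\sigma_\alpha}\bar w_i(\sigma,a).
\]
For almost all $x$ with respect to any tame ultrafilter,
\begin{equation}\label{eq:split}
F(\sigma+x)=\sum_{a\in\sigma_\alpha}w_i(\sigma+x,a)+\Delta_i^w(\sigma,x),
\end{equation}
and the same holds for $\bar F$ and $\bar w$. Using~\eqref{eq:wr}, we obtain
\begin{equation}\label{eq:harm}
\lim_{x\to q}F(\sigma+x)=\lim_{x\to q}\bar F(\sigma+x)=\bar F(\sigma)\qquad\text{for all }\sigma .
\end{equation}
The set of ultrafilters satisfying~\eqref{eq:harm} in place of $q$ is closed. It is also closed under $\oplus$: the inner limit turns either function into $\bar F$, and the outer limit preserves $\bar F$. So $r$ satisfies~\eqref{eq:harm}, by~\eqref{eq:stable}. Along $r$, both the left side of~\eqref{eq:split} and the sum on its right side therefore tend to the finite number $\bar F(\sigma)$. Hence $\Delta_i^w(\sigma,x)$ tends to $0$.

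(4) We may assume $\beta\in u$. Let $w'(\tau,a,s)$ be the average of $w(\tau+\{(\beta,b)\},a,s)$ over $b\in L_{\hgt(\tau)}$. This is a weight. Suppose that $i$ escapes $w'$ along $d_\beta$, and fix $\sigma$. A change in row $\beta$ affects neither $z_i$ nor row $\alpha$. So whenever $\hgt(\sigma+x)=\hgt(x)$, the average of $\Delta_i^w(\sigma,x+\{(\beta,b)\})$ over $b\in L_{\hgt(x)}$ equals $\Delta_i^{w'}(\sigma,x)$. By Markov's inequality, for each $\varepsilon>0$ the set $\{x:\Delta_i^w(\sigma,x)<\varepsilon\}$ has measure $1$ for the measure $\mu$ defined from $d_\beta$. By Lemma~\ref{lem:row}(1), it lies in $p_\beta$. So $i$ escapes $w$ along $p_\beta$.

(5) We show by induction that $p_\beta$ and $e_\beta$ are good for $\alpha\le\beta<\theta$, and that $d_\beta$ is good for $\alpha<\beta\le\theta$. We have seen that $D$-limits preserve goodness. In view of (1), (3) and (4), the only remaining case is $d_\beta$ with $\cf(\beta)>\omega$. Choose $\delta\in[\alpha,\beta)$ with $u\cap\beta\subseteq\delta+1$. For every $i$, the ultrafilters $d_\beta$ and $e_\delta$ contain the same sets with support $u\cup u_i$. So the same indices escape $w$ along both.
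\end{proof}

\begin{Cor}\label{cor:BC}
$\bP$ forces that $\dot X$ is not smz.
\end{Cor}

\begin{proof}
Otherwise there are a name $\dot t$ for an element of $\prod_{a\in L}2^{\hgt(a)}$ and a condition $B$ forcing that each $\dot z_i$ extends $\dot t(a)$ for infinitely many $a\in\dot g_\alpha$. Choose $u\ni\alpha$ so large that we may assume $B\in\bP_u$ and that $\dot t$ is read by a function $t$ on $\Sigma_u$. Let $w(\sigma,a,s)$ be $1$ if $s=t(\sigma)(a)$, and $0$ otherwise. Fix an $i$ that escapes $w$ along $e$. For $\sigma\in\Sigma_{u\cup u_i}$, consider the finite set
\[
H(\sigma)=\{a\in\sigma_\alpha:t(\sigma)(a)\subseteq z_i(\sigma)\}.
\]
The function $\Delta_i^w(\sigma,x)$ takes integer values, so it vanishes for $e$-almost all $x$. Together with the continuity of $t$ and $z_i$, this gives $(\forall^ex)\ H(\sigma+x)=H(\sigma)$. So the level sets of $H$ are open.

Choose $C\le B$ on which $H$ has a constant value $H^*$. If a condition below $C$ forces that $a\in\dot g_\alpha$ and $\dot t(a)\subseteq\dot z_i$, then $a\in H(\sigma)$ for each of its points $\sigma$, and so $a\in H^*$. Thus $C$ forces that there are only finitely many such $a$, a contradiction.
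\end{proof}

\subsection{The dual Borel Conjecture}

Here we use the genericity of $\Pi_\alpha$.

\begin{Lem}\label{lem:match}
For every countable $Y\subseteq K$ there is an $i$ such that, for all $\sigma\in\Sigma_{u_i}$ and $y\in Y$, there are infinitely many $n$ with $\Pi_\alpha[f_{i,\sigma}](n)=y(n)$.
\end{Lem}

\begin{proof}
The model $V_\alpha[\Sigma]$ contains $Y$, the chosen basis of $\cV(d_\alpha)$, and the family of all $[f_{i,\sigma}]$. The restriction of $\Pi_\alpha$ to the basis is generic over this model for the forcing of countable partial functions into $K$. So it suffices to extend a given condition $h$ to one that guarantees the conclusion.

Let $\cV_0$ be the span of $\dom(h)$, a countable set. There is an $i$ such that $[f_{i,\sigma}]\notin\cV_0$ for all $\sigma\in\Sigma_{u_i}$. Otherwise, uncountably many $i$ would have points $\sigma_i$ giving one and the same vector $[f_{i,\sigma_i}]$. By Lemma~\ref{lem:suslin}, two of these points have a common extension, contradicting~\eqref{eq:sep}.

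Fix such an $i$. Let $E$ be the countable set of basis vectors outside $\dom(h)$ that occur in some $[f_{i,\sigma}]$. For $h'\in K^E$, the condition $h\cup h'$ determines $\Pi_\alpha[f_{i,\sigma}]$. As a function of $h'$, this value is a constant plus a nonempty finite sum of distinct coordinates. So it is a continuous open map from $K^E$ to $K$. The elements of $K$ that agree infinitely often with each $y\in Y$ form a comeager set. Since $\Sigma_{u_i}$ is countable, comeager many $h'$ work.
\end{proof}

For a letter $a$ and $j\in\omega$, let
\[
Z(a,j)=\bigl\{z\in2^\omega:\ \text{for some $n$ with }j\le n<\hgt(a),\ a^n\text{ is onto and }a^n(z)=0\bigr\}.
\]
This set has measure at most $\sum_{n\ge j}2^{-n}=2^{1-j}$. Hence
\[
\dot Z=\bigcap_m\bigcup_{j\ge m}Z(\dot a_{\alpha,j},j)
\]
is a name for a null set.

\begin{Lem}\label{lem:dBC}
$\bP$ forces $\dot X+\dot Z=2^\omega$. So $\dot X$ is forced not to be sm.
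\end{Lem}

\begin{proof}
For $x\in G$ with $x_\alpha\neq\emptyset$, let $a_x$ be the first letter of $x_\alpha$. We first show that for all $i$, $\sigma$ and $n$, the set
\begin{equation}\label{eq:first}
A=\bigl\{x:\ x_\alpha\ne\emptyset,\ \ \hgt(a_x)>n,\ \ a_x^n\text{ is onto},\ \ a_x^n(z_i(\sigma+x))=\Pi_\alpha[f_{i,\sigma}](n)\bigr\}
\end{equation}
lies in $e$. By Lemma~\ref{lem:row}(3), it lies in $p_\alpha$. If $x\in A$ and $r\in\cT$, then $(\forall^ry)\ x+y\in A$, by tameness and~\eqref{eq:cont}. So $\{q\in\cT:A\in q\}$ is stable, and $A\in e_\alpha$. As $A$ has support $u_i\cup\{\alpha\}\subseteq\alpha+1$, we get $A\in e$.

Now let $\dot t$ be a name for a real, read by $t:\Sigma_u\to2^\omega$, where $\alpha\in u$. For $\sigma\in\Sigma_u$, define $y_\sigma\in K$ by
\[
(\forall^ex)\ \ a_x^n(t(\sigma+x))=y_\sigma(n)\qquad(n\in\omega).
\]
Apply Lemma~\ref{lem:match} to $Y=\{y_\sigma:\sigma\in\Sigma_u\}$ to get an index $i$. We claim that $\bP$ forces $\dot z_i+\dot t\in\dot Z$.

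Let $m\in\omega$ and $B\in\bP_v$ be given, where $v\supseteq u\cup u_i$. Pick $\sigma\in B$ such that $j=|\sigma_\alpha|$ is at least $m$. Pick $n\ge j$ with $\Pi_\alpha[f_{i,\sigma}](n)=y_{\sigma\on u}(n)$. Since the set~\eqref{eq:first} lies in $e$, for $e$-almost all $x$ the point $\tau=\sigma+x$ satisfies:
\begin{itemize}
\item $\tau\in B$, and $a_x$ is the $j$-th letter of $\tau_\alpha$;
\item $n<\hgt(a_x)$, the map $a_x^n$ is onto, and $a_x^n(z_i(\tau))=a_x^n(t(\tau))$.
\end{itemize}
Fix such an $x$. A neighborhood of $\tau$ inside $B$ forces that $\dot a_{\alpha,j}=a_x$, and that $\dot z_i$ and $\dot t$ agree with $z_i(\tau)$ and $t(\tau)$ up to $\hgt(a_x)$. By linearity, it forces $\dot z_i+\dot t\in Z(\dot a_{\alpha,j},j)$. As $B$ and $m$ were arbitrary, the claim follows.
\end{proof}

Theorem~A follows from Corollaries~\ref{cor:card} and~\ref{cor:BC} and Lemma~\ref{lem:dBC}.

\section{A word on the Laver model}\label{sec:laver}

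We now prove Theorem~B. The Laver, Mathias and Miller models are obtained from a model of CH by a countable support iteration of length $\omega_2$ of the respective forcing. The following consequence of the Laver property is an instance of \cite[Theorem~6.6]{MHD}. It is also a special case of the principle $\diamondsuit(\mathsf{LP})$ in \cite[Corollary~3.4]{BD}.

\begin{Fact}\label{fact:diamond}
Let $(b_j)_{j\in\omega}$ be a ground model sequence of nonempty finite sets. Each of the three models satisfies the following. If $F:2^{<\omega_1}\to\prod_jb_j$ is Borel on each $2^\xi$, then there are sets $R_\xi(j)\subseteq b_j$ of size at most $j+1$ (for $\xi<\omega_1$ and $j\in\omega$) such that for every $f\in2^{\omega_1}$ the set
\[
\{\xi<\omega_1:(\forall j)\ F(f\on\xi)(j)\in R_\xi(j)\}
\]
is stationary.
\end{Fact}

\subsection{Translating a perfect subgroup}

Identify reals with subsets of $\omega$, and let $Q$ be the countable group of finite sets. A \emph{block sequence} is a sequence $\bar c=(c_n)_{n\in\omega}$ of nonempty finite sets with $\max c_n<\min c_{n+1}$. The unions of blocks of $\bar c$ form a perfect subgroup $P(\bar c)$ of $2^\omega$.

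Put $\delta_0=1/2$, $\delta_{j+1}=\delta_j^2/8$ and $r_j=4/\delta_j$. By Ramsey's theorem, we can divide $\omega$ into consecutive intervals $I_j$ such that every coloring of $[I_j]^2$ with $j+1$ colors has a homogeneous set of size $r_j$. Call a graph on $I_j$ \emph{rich} if it has no independent set of size $r_j$. Then
\begin{equation}\label{eq:ramsey}
\text{any $j+1$ rich graphs on $I_j$ have a common edge,}
\end{equation}
since otherwise we could color each pair by a graph that omits it. Let $b_j$ be the finite set of functions from $\prod_{l<j}[I_l]^2$ to the set of rich graphs on $I_j$. These objects are chosen in the ground model.

For $s\in\prod_j[I_j]^2$, let $\bar c*s$ be the block sequence whose $j$-th block is $c_m+c_n$, where $s(j)=\{m,n\}$.

\begin{Lem}\label{lem:graphs}
Let $C\subseteq 2^\omega$ be closed with $\Leb(C)>1/2$, let $\bar c$ be a block sequence, and let $(y_j)_{j\in\omega}$ be reals. There is a sequence $(\Phi_j)_{j\in\omega}\in\prod_jb_j$, depending on these data in a Borel way, with the following property. If $s\in\prod_j[I_j]^2$ and $s(j)$ is an edge of $\Phi_j(s\on j)$ for all $j$, then some real $t$ satisfies
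\[
t+P(\bar c*s)\subseteq C\qquad\text{and}\qquad t+y_j\in C+Q\ \text{ for all }j.
\]
\end{Lem}

\begin{proof}
For $\nu\in\prod_{l<j}[I_l]^2$ we define a closed set $E_\nu$ and the graph $\Phi_j(\nu)$, starting with $E_\emptyset=C$. If $\Leb(E_\nu)<\delta_j$, let $\Phi_j(\nu)$ be the complete graph, and assign the empty set to all successors of $\nu$.

Suppose that $\Leb(E_\nu)\ge\delta_j$. The continuous function $y\mapsto\Leb(E_\nu\cap(C+y))$ has mean greater than $\delta_j/2$. So there is a first $q$, in a fixed enumeration of $Q$, such that
\[
E'=E_\nu\cap(C+y_j+q)
\]
has measure $\varepsilon\ge\delta_j/2$. For $\{m,n\}\in[I_j]^2$ put
\[
E_{\nu^\frown\{m,n\}}=E'\cap(E'+c_m+c_n),
\]
and let $\{m,n\}$ be an edge of $\Phi_j(\nu)$ iff this set has measure at least $\delta_{j+1}$. This graph is rich. Indeed, an independent set of size $r=r_j$ would give $r$ translates $E'+c_m$ whose pairwise intersections have measure less than $\varepsilon^2/2$. The Cauchy--Schwarz inequality for the sum of their characteristic functions would yield $r^2\varepsilon^2<r\varepsilon+r^2\varepsilon^2/2$, whereas $r\varepsilon\ge2$. All these definitions are Borel in the data.

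If $s$ is as in the statement, the sets $E_{s\on j}$ are compact, nonempty and decreasing. Take $t$ in their intersection. Then $t+y_j\in C+Q$ for all $j$. Writing $c'_j$ for the blocks of $\bar c*s$, we have $E_{s\on(j+1)}+\{0,c'_j\}\subseteq E_{s\on j}$. So $t$ plus any finite sum of these blocks lies in $C$. As $C$ is closed, $t+P(\bar c*s)\subseteq C$.
\end{proof}

\subsection{The strongly meager set}

Write $\bar c'\le^*\bar c$ if all but finitely many blocks of $\bar c'$ are unions of blocks of $\bar c$. This relation is transitive, and it implies $P(\bar c')\subseteq P(\bar c)+Q$.

For each infinite $\xi<\omega_1$, fix an enumeration of $\xi$ in type $\omega$ and a nondecreasing cofinal sequence $(\xi_n)_{n\in\omega}$. A $\le^*$-decreasing sequence $(\bar c^{\,\eta})_{\eta<\xi}$ has a \emph{canonical lower bound} $\bar c$, which depends on it in a Borel way: let $c_n$ be the first block of $\bar c^{\,\xi_n}$ that lies above $c_0,\dots,c_{n-1}$ and is a union of blocks of $\bar c^{\,\xi_m}$ for each $m\le n$.

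\begin{proof}[Proof of Theorem B]
Use elements $f\in2^{\omega_1}$ to code a closed set $C$ of measure greater than $1/2$, followed by a sequence $(\bar c^{\,\eta},x_\eta)_{\eta<\omega_1}$ in which the $\bar c^{\,\eta}$ are $\le^*$-decreasing block sequences and the $x_\eta$ are reals. Each object takes $\omega$ consecutive bits. For $\xi$ in a fixed club of infinite ordinals, $f\on\xi$ then codes $C$ and the first $\xi$ pairs. For such a code, let $F(f\on\xi)$ be the sequence given by Lemma~\ref{lem:graphs} for $C$, the canonical lower bound of $(\bar c^{\,\eta})_{\eta<\xi}$, and the fixed enumeration of $(x_\eta)_{\eta<\xi}$. Elsewhere let $F$ be constant. Take sets $R_\xi(j)$ as in Fact~\ref{fact:diamond}.

For each $\xi$, use~\eqref{eq:ramsey} to choose $s_\xi\in\prod_j[I_j]^2$ recursively, so that $s_\xi(j)$ is an edge of $\Phi(s_\xi\on j)$ for all $\Phi\in R_\xi(j)$.

Now define $\bar c^{\,\xi}$ and $x_\xi$ by recursion. For finite $\xi$, let $\bar c^{\,\xi}$ be the sequence of singletons. For infinite $\xi$, let $\bar c^{\,\xi}=\bar c*s_\xi$, where $\bar c$ is the canonical lower bound of the earlier sequences. In both cases choose $x_\xi\in P(\bar c^{\,\xi})$ different from all earlier $x_\eta$. We claim that the uncountable set $X=\{x_\xi:\xi<\omega_1\}$ is sm.

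Let $Z$ be null, and choose a closed set $C$ of measure greater than $1/2$ that is disjoint from $Z+Q$. Let $f$ code $C$ and the sequence just constructed. At some $\xi$ in the club, the sets $R_\xi(j)$ capture $F(f\on\xi)$. Lemma~\ref{lem:graphs}, applied to $s_\xi$, then shows:
\begin{equation}\label{eq:t}
\text{There is a $t$ with $t+P(\bar c^{\,\xi})\subseteq C$ and $t+x_\eta\in C+Q$ for all $\eta<\xi$.}
\end{equation}
For $\eta\ge\xi$ we have $x_\eta\in P(\bar c^{\,\xi})+Q$. So $t+X\subseteq C+Q$, which is disjoint from $Z$. This proves the claim.

Finally, let $(M_\beta)_{\beta<\omega_2}$ be the intermediate models of the Laver iteration. The sequence $(\bar c^{\,\xi},x_\xi)_{\xi<\omega_1}$ lies in some $M_\beta$. For a null set coded in $M_{\beta+1}$, we can choose $C$ in $M_{\beta+1}$. For the corresponding $\xi$, statement~\eqref{eq:t} is $\Sigma^1_1$ with parameters in $M_{\beta+1}$, so it holds there. Hence $X\in M_\beta$ is sm in $M_{\beta+1}$, an extension of $M_\beta$ by one Laver real.
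\end{proof}

\end{document}
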